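\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\vspace{.1in}\noindent{\bf #1}}

\newtheorem{Theorem}{Theorem}

\begin{document}

\title{Exact critical exponents for a parity conserving branching annihilating random walk.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a one dimensional branching annihilating random walk with conserved parity has the
critical exponents $\beta/\nu_\perp=1/2$, $\nu_\perp=2$ and, in time average, $\eta=0$,
as conjectured for its universality class.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Consider particles on $\Z$, or on the ring $\Z/N\Z$, with at most one particle per site.
A particle at $i$ jumps to $i+1$ at rate $p$, and at rate $q=1-p$ it gives birth to two particles,
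at $i+1$ and $i+2$. Two particles on the same site annihilate at once, so the parity of the
number of particles never changes. Swart and Vrbensk\'y \cite{SV} introduced this process as the system of domain
walls of the one-sided rebellious voter model, a variant of a model in \cite{SS}.
Its phase transition is expected to lie in the parity conserving class. This class was found in
\cite{GKT} and is, after directed percolation, the main universality class of transitions into an absorbing state.

Near the critical point $p_c$ the stationary density should vanish like $|p-p_c|^{\beta}$ and the correlation
length should diverge like $|p-p_c|^{-\nu_\perp}$. At $p_c$ the density on a ring of $N$ sites should be of order
$N^{-\beta/\nu_\perp}$, and the mean number of descendants of a pair of particles on $\Z$ should be of order $t^{\eta}$.
The conjectured values are
\begin{equation}\label{conj}
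\eta=0,\qquad \beta/\nu_\perp=\tfrac12,\qquad \nu_\perp=2 .
\end{equation}
The first two go back to Jensen \cite{Jen}, and simulations give $\eta=0.0000(2)$ and
$\beta/\nu_\perp=0.5000(6)$ \cite{Park1}. Park \cite{Park2} argued for the third, against earlier estimates near $1.84$;
see also the recent simulations in \cite{Gra}. Explaining why $\eta=0$ is posed as an open problem in
\cite[Section VII]{AGKSZ}. The field theory of \cite{CT} has no small parameter, the duality of \cite{MSS} relates
exponents without fixing them, and the model solved in \cite{Sud} has no transition.
To our knowledge none of the values (\ref{conj}) has been derived, rigorously or otherwise, for any member of the class.
Here we derive all three for the process above.

\vspace{.1in}

\noindent
{\bf Notation.} We write $Y_t$ for the configuration at time $t$, $Y_t(j)\in\{0,1\}$ for the state of site $j$, and $|Y_t|$ for the number of particles.
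On the ring, jumps alone lead from any odd configuration to a single particle at any given site, so there is a unique
stationary law $\pi$ on odd configurations. Let $\rho_N$ be the probability under $\pi$ that a given site is occupied,
and $\chi_N$ the probability that there is exactly one particle. The letters $c,C$ denote positive absolute constants,
which may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$.

\begin{Theorem}\label{T1}
Let $p\in[\frac14,\frac34]$, $\eps=|p-q|$ and $N\ge3$.

\noindent (a) If $p\ge\frac12$ then
\[
\rho_N\asymp\frac{1}{N^{1/2}+\eps N},\qquad \chi_N\asymp N^{-1/2}+\eps .
\]
(b) If $p\le\frac12$ then $\rho_N\asymp N^{-1/2}+\eps$, and more precisely
\[
cN^{-1/2}e^{-C\eps^2N}\;\le\;\rho_N-\frac{\eps}{2q}\;=\;\frac{p}{2q}\,\chi_N\;\le\;CN^{-1/2}e^{-c\eps^2N}.
\]
(c) If $p=\frac12$, the process on $\Z$ started from particles at $1$ and $2$ satisfies
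\[
\int_0^\infty E[Y_t(j)]\,dt=2\quad\mbox{for all $j\ge1$},\qquad\quad
\frac1T\int_0^TE|Y_t|\,dt\asymp1\quad\mbox{for $T\ge1$}.
\]
\end{Theorem}

\noindent\textbf{Remarks.}

\noindent
\textbf{1.} At $p=\frac12$ the mean number of particles on the ring is of order $N^{1/2}$, which is the statement
$\beta/\nu_\perp=\frac12$. The value $\nu_\perp=2$ appears in two ways. The critical window has width $N^{-1/2}$ on
both sides of $p=\frac12$, and for $p<\frac12$ the density converges exponentially in $N$, with a
correlation length of order $\eps^{-2}$. Part (c) gives $\eta=0$, and traces it to an exact sum rule.
As $N\to\infty$, $\rho_N$ and $\chi_N$ converge to the values given by the formulae fitted to simulations in \cite{SV}
(see (\ref{lin}) below). Those limits contain no length scale, and the subject of this paper is the dependence on $N$.

\noindent
\textbf{2.} Here is a heuristic reason for the exponent $\frac12$. We shall see that at $p=\frac12$ the generator is a multiple of
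the square of an operator which turns a parity variable, of modulus one, into a particle density.
Because the system drifts, the generator acts on large scales as a first derivative in space.
Its square root, and hence the density, should therefore scale as $(\mbox{length})^{-1/2}$.

\noindent
\textbf{3.} The theorem concerns one model, and we do not prove universality. We obtain $\eta=0$ for time averages,
not for each fixed time. The dynamic exponent $z\approx1.74$ \cite{Park1}, which does not appear to be a simple rational,
is not determined by our method.

\vspace{.1in}

The proof uses parity variables, as do Tribe, Yip and Zaboronski \cite{TYZ} for annihilating Brownian motions.
They enlarge the multi-time particle intensities by parity, or spin, variables at the last time. They recover particles
from spins by a first order operation, and identify the mixed correlations through the linear equation that these solve.
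With branching we have no Pfaffian solution, but there is an exact relation between mixed correlations, and this is enough.
The main tool is the operator $Q$ of Step 1. In Jordan--Wigner variables it is a sum of linear and cubic fermionic terms.
Its form was suggested by the self-adjoint supercharges for Majorana chains of O'Brien and Fendley \cite{OF} and of Sannomiya and Katsura \cite{SK}.
No result from these papers is assumed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proof.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We work with configurations $y\in\{0,1\}^N$, which we also regard as subsets of $\{1,\ldots,N\}$.
Write $y^i$ for $y$ with the state of site $i$ switched, and put $X_if(y)=f(y^i)$. Functions of $y$ also act as multiplication operators. Set
\[
\kappa=p-q,\qquad n(y)=y_N,\qquad r_i(y)=py_i+qy_{i-1}\quad(1\le i\le N),
\]
always with the convention $y_0=0$. We use the two generators
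\begin{align*}
G&=\sum_{i<N}r_i(X_iX_{i+1}-1)+r_N(X_N-1),\\
G^\circ&=\sum_{i<N}r_i(X_iX_{i+1}-1)+r_N(X_NX_1-1)+qn(X_1X_2-1).
\end{align*}
The second generates the process on the ring, with expectation $E^\circ$. The first generates the {\em open chain},
with expectation $E$. This is the process on $\Z$, started with no particles to the left of $1$ and observed on $\{1,\ldots,N\}$.
For a finite measure $\omega$ we write $E_\omega=\sum_y\omega(y)E_y$.

The spin variables and the occupation time of the last site are
\[
S_i(y)=(-1)^{y_1+\cdots+y_{i-1}},\qquad S(y)=S_{N+1}(y)=(-1)^{|y|},\qquad A_t=\int_0^tY_s(N)\,ds .
\]
In the open chain $S(Y_t)$ changes sign as particles leave at the right end.
We shall deduce Theorem \ref{T1} from the following exact identities for mixed spin and particle correlations.

\begin{Theorem}\label{T2}
Let $0<p<1$, and let the measures $\mu,\omega$ and the number $m$ be given by either
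\[
\begin{array}{lllll}
\mbox{(R)}&N\ge3,&\mu=\pi,&\omega(f)=q\,\pi\big(n(f+X_1f)\big),&m=p\chi_N,\quad\mbox{or}\\[3pt]
\mbox{(L)}&N\ge2,&\mu=\delta_{\{1\}},&\omega=q\,\delta_{\{1,2\}},&m=p.
\end{array}
\]
Then for all $t\ge0$ and $\lambda\in\R$ the open chain satisfies
\begin{align}
E_\omega\big[e^{-\lambda A_t}\big]+E_\mu\Big[\Big(\kappa+\lambda\,\frac{1+S(Y_t)}2\Big)e^{-\lambda A_t}\Big]&=m,\label{main}\\
E_\omega\Big[\frac{1-S(Y_t)}2\Big]&=q\,E_\mu[Y_t(N)].\label{aux}
\end{align}
\end{Theorem}

The coefficient of $\lambda^k$ in (\ref{main}) relates integrated particle correlations at $k$ times to those at $k-1$ times with a final spin.
We record the first two coefficients. In case (R) the measure $\omega$ has mass $2q\rho_N$, so $\lambda=0$ gives
\begin{equation}\label{lin}
p\chi_N=\kappa+2q\rho_N .
\end{equation}
In both cases, differentiating at $\lambda=0$ gives
\begin{equation}\label{first}
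E_\omega[A_t]+\kappa E_\mu[A_t]=P_\mu\big(S(Y_t)=1\big).
\end{equation}
Steps 1--3 prove Theorem \ref{T2}, and Steps 4--7 deduce Theorem \ref{T1}.

\step{Step 1. A square root of the generator.}
Define
\[
Q=\sum_{i=1}^NS_i\,r_i\,X_i .
\]
Switching site $i$ reverses $S_j$ exactly when $j>i$, and affects $r_j$ only when $j\in\{i,i+1\}$.
Hence the term $(i,i)$ in the expansion of $Q^2$ is
\[
r_i(y)\,r_i(y^i)=(py_i+qy_{i-1})\big(p(1-y_i)+qy_{i-1}\big)=qy_{i-1},
\]
and for $i<j$ the terms $(i,j)$ and $(j,i)$ add up to
\[
S_iS_j\,r_i\,\big(r_j(y)-r_j(y^i)\big)X_iX_j .
\]
This vanishes unless $j=i+1$. In that case $S_iS_j=1-2y_i$ and the bracket is $q(2y_i-1)$. Therefore
\begin{equation}\label{Q2}
Q^2=q\sum_{i<N}y_i-q\sum_{i<N}r_iX_iX_{i+1}.
\end{equation}
Now add a boundary term, and put
\[
D_\lambda=Q+V_\lambda,\qquad V_\lambda=S\,\Big(\frac{\kappa+\lambda}2+qn\Big).
\]
We have $V_\lambda^2=\frac14(\kappa+\lambda)^2+q(p+\lambda)n$. Also $V_\lambda(y)+V_\lambda(y^i)$ is zero for $i<N$,
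and equals $qS(2n-1)=-qS_N$ for $i=N$. Thus $QV_\lambda+V_\lambda Q=-qr_NX_N$.
Since $\sum_{i\le N}r_i=\sum_{i<N}y_i+pn$, we obtain
\begin{equation}\label{D2}
D_\lambda^2=\tfrac14(\kappa+\lambda)^2-q\,(G-\lambda n).
\end{equation}
In particular $D_\lambda$ commutes with $G-\lambda n$.

We need the action of these operators on the functions $1$ and $S$. If $U_i=S_i(\frac\kappa2+qy_{i-1})$ then
$U_i-U_{i+1}=S_ir_i$. So the sum $Q1$ telescopes to $\frac\kappa2-V_0$. Every $X_i$ reverses $S$, so $Q$ maps the function $S$
to $-S\cdot Q1$. Writing $B=D_0+\frac\kappa2$, we find
\begin{equation}\label{action}
D_\lambda1=\tfrac12(\kappa+\lambda S),\qquad B1=\kappa,\qquad BS=\kappa+2qn .
\end{equation}
The last equation produces a particle from a spin, as the space derivative does in \cite{TYZ}.

\step{Step 2. The initial laws.}
We claim that in both cases of Theorem \ref{T2}, for every function $f$,
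\begin{equation}\label{init}
\mu(Bf)=m\,f(\emptyset)-\omega(f).
\end{equation}
The law $\mu$ lives on odd configurations, where $Bf=Qf-qnf$. At $y=\{1\}$ this equals
$pf(\emptyset)-qf(\{1,2\})$, which settles case (L).

For case (R) put $Q^\circ=Q+qnX_1$. The anticommutator of $S_ir_iX_i$ with $nX_1$ is
\[
\big(S_i(y)\,r_i(y)\,n(y^i)+n(y)\,S_i(y^1)\,r_i(y^1)\big)X_1X_i .
\]
Since $N\ge3$, this equals $pn$ for $i=1$, $-qnX_1X_2$ for $i=2$, zero for $2<i<N$, and $Sr_NX_NX_1$ for $i=N$.
Using (\ref{Q2}) and $(nX_1)^2=n$ we get $(Q^\circ)^2=-qH$, where
\[
H=\sum_{i<N}r_iX_iX_{i+1}-S\,r_NX_NX_1+qnX_1X_2-|y| .
\]
The rows of the matrix $H$ indexed by odd configurations are those of $G^\circ$, so $\pi H=0$.
The even rows differ from those of $G^\circ$ only in the signs of some off-diagonal entries.

Consider the signed measure $\sigma=\pi Q^\circ$, which lives on even configurations. As $H$ commutes with $Q^\circ$, we have $\sigma H=0$.
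The row of $H$ indexed by $\emptyset$ is zero. So for every even $z\ne\emptyset$,
\[
|z|\,|\sigma(z)|\le\sum_{y\ne z,\emptyset}|\sigma(y)|\,G^\circ(y,z).
\]
The total jump rate from $y$ is $|y|$. Thus the row vector $h(z)=|z|\,|\sigma(z)|$ satisfies $0\le h\le hJ$, where $J$ is the jump matrix
of the ring process restricted to non-empty even configurations. Each of these configurations can reach $\emptyset$, so $J^k\to0$ and $h=0$.
Hence $\sigma$ is concentrated at $\emptyset$. Only single particle configurations contribute to $\sigma(\emptyset)$, each with weight $p$, and so
\[
\pi(Q^\circ f)=p\chi_N\,f(\emptyset).
\]
On odd configurations $Bf=Q^\circ f-qn(f+X_1f)$, and (\ref{init}) follows.

\step{Step 3. Mixed spin and particle correlations.}
Let
\[
u_t(y)=E_y\big[e^{-\lambda A_t}\big],\qquad v_t(y)=E_y\big[S(Y_t)\,e^{-\lambda A_t}\big].
\]
By the Feynman--Kac formula both solve the finite linear system $\partial_tf_t=(G-\lambda n)f_t$, with initial values $1$ and $S$.
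By (\ref{D2}), $D_\lambda u_t$ solves it too. By (\ref{action}) this solution has the same initial value as $\frac12(\kappa u_t+\lambda v_t)$,
so the two agree for all $t$. On odd configurations $D_\lambda f=Bf-\frac12(\kappa+\lambda)f$, and therefore, on such configurations,
\[
Bu_t=\kappa u_t+\tfrac\lambda2(u_t+v_t).
\]
Integrate against $\mu$ and use (\ref{init}) with $u_t(\emptyset)=1$. This gives (\ref{main}).

Next let $w_t(y)=E_y[\frac12(1-S(Y_t))]$. The operator $B$ commutes with $G$, and maps $\frac12(1-S)$ to $-qn$ by (\ref{action}).
Hence $Bw_t(y)=-qE_y[Y_t(N)]$. Since $w_t(\emptyset)=0$, (\ref{init}) gives (\ref{aux}). This proves Theorem \ref{T2}.

\step{Step 4. Two bounds on the speed.}
Give each site a jump clock of rate $p$ and a branching clock of rate $q$, which act only when that site is occupied.
These independent Poisson clocks drive the ring and the open chain from all initial configurations at once.

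{\em (i) The open chain is empty from time $\tau_N$ onwards, where $\tau_N$ is a sum of $N$ independent exponential variables of rate $p$
that does not depend on the initial configuration.}
Indeed, once sites $1,\ldots,k-1$ are empty they stay empty, and site $k$ is then permanently empty after the next ring of its jump clock.

{\em (ii) Let $N\ge3$. Take two processes, each a ring process or an open chain, which initially agree on $\{3,\ldots,N\}$. They agree at site $N$
throughout $[0,N/16]$, except on an event of probability at most}
\[
\delta=3e^{-N/4}.
\]
To see this, start a marker at $2$, and move it from $k$ to $k+2$ whenever a clock at $k-1$ or $k$ rings.
The two sets of rules differ only in their effect on sites $1$ and $2$, so the processes always agree strictly to the right of the marker.
The marker moves at rate $2$. By the exponential Markov inequality, it reaches or passes $N$ by time $t$ with probability at most
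$\exp(2t(e-1)-(N-2)/2)$. For $t=N/16$ this is at most $\delta$.

\step{Step 5. Upper bounds on the ring.}
In this step and the next we use case (R). Let $T=N/16$ and $0<\lambda\le1$, and put $\psi(t)=E^\circ_\pi[e^{-\lambda A_t}]$.
Since $\psi(t)=\pi e^{t(G^\circ-\lambda n)}1$ and $\pi G^\circ=0$,
\[
\psi'(t)=-\lambda\,E^\circ_\pi\big[Y_0(N)\,e^{-\lambda A_t}\big].
\]
For $t\le T$, Step 4(ii) shows that $u_t(y)$ and $u_t(y^1)$ are both within $\delta$ of $E^\circ_y[e^{-\lambda A_t}]$. Hence
\[
\Big|E_\omega\big[e^{-\lambda A_t}\big]+\frac{2q}\lambda\psi'(t)\Big|\le2\delta,\qquad
\Big|E_\pi\big[e^{-\lambda A_t}\big]-\psi(t)\Big|\le\delta .
\]
Bounding the spin in (\ref{main}) by $1$, we arrive at the differential inequality
\begin{equation}\label{ode}
p\chi_N\le-\frac{2q}\lambda\,\psi'(t)+(\kappa+\lambda)\,\psi(t)+4\delta,\qquad0\le t\le T .
\end{equation}

Suppose first that $\kappa\ge-N^{-1/2}$. Take $\lambda=N^{-1/2}$, so that $\kappa+\lambda\ge0$, and average (\ref{ode}) over $[0,T]$.
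As $0\le\psi\le1$, we get $p\chi_N\le2q/(\lambda T)+\kappa+\lambda+4\delta$. By (\ref{lin}),
\begin{equation}\label{up1}
\rho_N\le CN^{-1/2}\qquad\mbox{if }\kappa\ge-N^{-1/2}.
\end{equation}
If $\kappa=\eps>0$ then (\ref{first}) gives $\eps E_\pi[A_T]\le1$, while $E_\pi[A_T]\ge T(\rho_N-\delta)$ by Step 4(ii).
So $\rho_N\le16/(\eps N)+\delta\le C/(\eps N)$. Together with (\ref{up1}) and (\ref{lin}), this proves both upper bounds in (a).

Suppose next that $\kappa=-\eps<-N^{-1/2}$. Take $\lambda=\eps/2$ and put $\theta=\eps^2/(8q)$. Then (\ref{ode}) reads
\[
(p\chi_N-4\delta)\,e^{\theta t}\le-\frac{4q}\eps\,\frac{d}{dt}\big(e^{\theta t}\psi(t)\big).
\]
Integrating over $[0,T]$, and using $\theta T\ge\eps^2N/96$ and $\eps^2N>1$, we find
\[
p\chi_N\le4\delta+\frac{\eps}{2(e^{\theta T}-1)}\le CN^{-1/2}e^{-c\eps^2N}.
\]
For $-N^{-1/2}\le\kappa\le0$ the same final bound follows from (\ref{lin}) and (\ref{up1}).
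The equality in (b) is (\ref{lin}). So the upper bounds in (b) are proved, including
\begin{equation}\label{up2}
\rho_N\le C(N^{-1/2}+\eps)\qquad\mbox{if }p\le\tfrac12 .
\end{equation}

\step{Step 6. Lower bounds on the ring.}
The spin $S(Y_t)$ equals $1$ once the open chain is empty, and $\omega$ has mass $2q\rho_N$.
So (\ref{aux}) and Step 4(i) give $E_\pi[Y_t(N)]\le2\rho_NP(\tau_N>t)$, and hence
\[
E_\pi[A_\infty]\le2\rho_NN/p\le8N\rho_N .
\]
Let $t\to\infty$ in (\ref{main}), discard the first term and apply Jensen's inequality. This yields
\begin{equation}\label{low}
p\chi_N\ge(\kappa+\lambda)\,e^{-8\lambda N\rho_N}\qquad\mbox{for all }\lambda\ge\max(0,-\kappa).
\end{equation}

If $p\ge\frac12$, take $\lambda=1/(N\rho_N)$. Then $p\chi_N\,N\rho_N\ge e^{-8}$, and the upper bound on $\chi_N$ from Step 5 gives
$\rho_N\ge c/(N^{1/2}+\eps N)$. By (\ref{lin}),
\[
p\chi_N\ge\eps+\frac{c}{N^{1/2}+\eps N}\ge c\,(N^{-1/2}+\eps),
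\]
as one sees by treating $\eps\le N^{-1/2}$ and $\eps>N^{-1/2}$ separately. This completes (a).

If $p\le\frac12$, take $\lambda=\eps+N^{-1/2}$. By (\ref{up2}), $\lambda N\rho_N\le C(1+\eps^2N)$, so (\ref{low}) gives
$\chi_N\ge cN^{-1/2}e^{-C\eps^2N}$. The same two cases show that $2q\rho_N=\eps+p\chi_N\ge c(N^{-1/2}+\eps)$. This completes (b).

\step{Step 7. The critical process on $\Z$.}
Let $p=q=\frac12$ and start from $\{1,2\}$. For $j\ge2$, the restriction of the process to $\{1,\ldots,j\}$ is the open chain with $N=j$.
Let $t\to\infty$ in (\ref{first}), in case (L). The right hand side tends to $1$ by Step 4(i), and $\kappa=0$, so
\[
\int_0^\infty E[Y_t(j)]\,dt=\frac1q=2 .
\]
This also holds for $j=1$, since site $1$ is occupied until the first ring of its jump clock and never afterwards.

It remains to estimate
\[
I(T)=\int_0^TE|Y_t|\,dt=\sum_{j\ge1}\int_0^TE[Y_t(j)]\,dt,\qquad T\ge1 .
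\]
The sites $j\le16T$ contribute at most $32T$. For $j>16T$, compare with the empty configuration using Step 4(ii) with $N=j$.
This shows that site $j$ contributes at most $3Te^{-j/4}$. Hence $I(T)\le CT$.

For the lower bound let $T\ge20$ and $j\le T/4$. By Step 4(i), the mean time for which site $j$ is occupied after $T$ is at most
\[
E\big[(\tau_j-T)^+\big]\le4e^{-T/4}E\big[e^{\tau_j/4}\big]=4e^{-T/4}\,2^j\le4(2/e)^{T/4}\le1 .
\]
Each such site therefore contributes at least $1$, and $I(T)\ge\lfloor T/4\rfloor$.
For $1\le T\le20$, site $1$ alone contributes at least $2(1-e^{-1/2})$. Thus $I(T)\asymp T$, which proves (c) and completes the proof of Theorem \ref{T1}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
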